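\documentclass{amsproc}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newcommand{\BC}{\mathbb{C}} \newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}} \newcommand{\BZ}{\mathbb{Z}}
\newcommand{\RN}{\mathrm{N}} \newcommand{\nd}{\mathrm{d}}
\newcommand{\CO}{\mathcal{O}} \newcommand{\CX}{\mathcal{X}}
\newcommand{\CD}{\mathcal{D}} \newcommand{\EE}{\mathbf{E}}
\newcommand{\fra}{\mathfrak{a}} \newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}} \newcommand{\frd}{\mathfrak{d}}
\newcommand{\frp}{\mathfrak{p}} \newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\leq}{\leqslant} \renewcommand{\geq}{\geqslant}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Gaussian Heuristic for Ideal Lattices]{The Gaussian Heuristic for Ideal Lattices over Cyclotomic Fields}
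\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, under the Riemann hypothesis for Hecke $L$-functions, we prove the Gaussian heuristic for random ideal lattices over cyclotomic fields of large degree $n$. For any norm within a polynomial factor of the Euclidean one, the number of lattice points in a ball of volume $V\geq n^{2+\eps}$ is asymptotic to $V$, and the shortest vector has the predicted length up to a factor $1+O(\log n/n)$, with probability tending to $1$.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

The Gaussian heuristic asserts that a typical lattice $\Lambda\subset\BR^n$ of covolume one has about $V$ nonzero points in a body of volume $V$. In particular, the length $\lambda_1(\Lambda)$ of its shortest nonzero vector should be close to the radius $\gamma_n\sim\sqrt{n/2\pi e}$ of the ball of volume one.

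On the space of all lattices, this was established by Siegel \cite{Sie} and Rogers \cite{Rog}. If $Z_V$ is the number of nonzero lattice points in the centered ball of volume $V$, then, for $n\geq3$,
\begin{equation}\label{eq:Rogers}
\EE\, Z_V=V,\qquad \EE\,(Z_V-V)^2\ll V.
\end{equation}
S\"odergren \cite{Sod} later obtained a Poisson limit law for the lengths of the short vectors.

The lattices of cryptography are often modules over a cyclotomic ring, and the heuristic is used for them as well; see for example \cite{DEP}. Gargava, Serban, and Viazovska \cite{GSV} justified it for modules of fixed rank $t\geq27$ over cyclotomic fields of degree $n\to\infty$. With Viglino \cite{GSVV}, they lowered the rank to $t\geq11$. In particular, for such $t$,
\begin{equation}\label{eq:GSVV}
\lambda_1(\Lambda)=\gamma_{tn}\big(1+O(\log n/n)\big)
\end{equation}
with probability $1-o(1)$. Their main tool is an analogue of the integral formula of Rogers.

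That formula is not available for modules of rank one, which are the {\it ideal lattices}. These are parametrized by a compact abelian group of dimension only $n-1$, the oriented Arakelov class group \cite{Sch}. Gargava and Viazovska \cite{GV} proved an asymptotic version of the first formula in \eqref{eq:Rogers} for cyclotomic ideal lattices, by means of Hecke's integral formula and subconvexity for the Dedekind zeta function. A mean value bounds $\lambda_1$ from below for most lattices. It does not bound $\lambda_1$ from above, since the mean could be carried by a few lattices with very many short vectors. As far as we know, even under the Riemann hypothesis, the best upper bounds for a typical ideal lattice have been those valid for every lattice, and these exceed $\gamma_n$ by a constant factor.

In this paper, we shall prove the Gaussian heuristic in rank one, including \eqref{eq:GSVV} for $t=1$, over all cyclotomic fields and for general convex bodies. The result is conditional on the Riemann hypothesis for Hecke $L$-functions, which is also the assumption in the work of de Boer, Ducas, Pellet-Mary, and Wesolowski \cite{BDPW} on random ideal lattices.

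As for the method, the mean value in \cite{GV} involves only the trivial character of the Arakelov class group, whereas we estimate a second moment over all its characters. The main new ingredient is an unconditional hybrid large sieve whose constant is linear in the degree.

For related work on other structured lattices, see \cite{CGM,HK}.

\subsection{Statement of Results}

Let $K$ be a cyclotomic field of degree $n$, and let $K_\BR=K\otimes\BR$ have its canonical Euclidean structure. An ideal lattice is a lattice $x\fra\subset K_\BR$, with $x\in K_\BR^\times$ and $\fra$ a fractional ideal. A {\it random} ideal lattice is one of covolume $1$, chosen according to the Haar probability measure (see \S\ref{sec:notation}).

By GRH we mean the Riemann hypothesis for $L(s,\chi)$, for all unitary Hecke characters $\chi$ of $K$, of finite or infinite order, that are unramified at every finite place.

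Call a convex body $B\subset K_\BR$ {\it $\kappa$-round} if it has volume $1$ and, for some $a>0$,
\begin{equation}\label{eq:round}
\{|x|\leq a\}\subset B\subset\{|x|\leq n^\kappa a\}.
\end{equation}
No symmetry is required. For example, the $\ell^p$-balls of volume $1$ ($1\leq p\leq\infty$) in any orthonormal coordinates are $1$-round. Define
\[
Z_V(\Lambda)=\#\big\{x\in\Lambda\cap V^{1/n}B: x\neq0\big\}.
\]

\begin{thm}\label{thm:main}
Assume GRH. Let $\kappa\geq1$ and $\eps>0$, and let $n$ be sufficiently large in terms of $\kappa$ and $\eps$. Let $B$ be $\kappa$-round, $n^{-\kappa}\leq\eta\leq1$, and $V_0>0$. Then, with probability at least $1-n^{2+\eps}/(\eta^3V_0)$, a random ideal lattice $\Lambda$ satisfies
\begin{equation}\label{eq:main}
|Z_V(\Lambda)-V|\leq\eta V\qquad\text{for all } V\geq V_0 .
\end{equation}
\end{thm}

Let $\lambda_B(\Lambda)$ be the least $\lambda>0$ for which $\lambda B$ contains a nonzero point of $\Lambda$.

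\begin{cor}\label{cor:main}
Under the same assumptions, for any $T\geq1$ we have
\[
1/T\leq\lambda_B(\Lambda)^n\leq T
\]
with probability at least $1-n^{2+\eps}/T$. In particular, with probability at least $1-n^{-1+\eps}$,
\[
\lambda_1(\Lambda)=\gamma_n\big(1+O(\log n/n)\big).
\]
\end{cor}

\subsection{Remarks on the Range of Volumes}

If $B$ is the Euclidean ball, then $Z_V$ is a multiple of the number $w>n$ of roots of unity in $K$. Hence \eqref{eq:main} with $\eta\leq\frac12$ fails at $V=w/2$ for every $\Lambda$, and the exponent $2$ in Theorem \ref{thm:main} cannot be lowered below $1$. One expects that $Z_V/w$ is asymptotically Poisson when $V\asymp w$. We do not prove this finer statement.

\subsection{Features of the Degree Aspect}

Estimates over a number field usually come with a constant of size $C^n$. Here such a loss would multiply $\lambda_1$ by $C$, so we must avoid it at every step.

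By Plancherel's theorem, the variance of the lattice point count, integrated over $V$, is a weighted second moment of $L\big(\frac12,\chi\big)$. The weight is the square of the Mellin transform of the body. For a fixed field, Gallagher's hybrid large sieve \cite{Gal} was extended to Hecke characters in \cite{Qi}, with a constant depending on the field. We use the same Plancherel argument, but with the body itself as the test function. The off-diagonal terms then measure the overlap of $B$ and $\alpha B$ for $\alpha\in K^\times$. We bound each overlap by log-concavity, and we count the $\alpha$ by the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}.

This large sieve applies to Dirichlet polynomials whose length is a small power of the discriminant. GRH allows us to pass from such polynomials to central values, by the method of Soundararajan \cite{Sou}.

\subsection*{Notation}

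The degree $n$ is always large, and $o(1)$ refers to $n\to\infty$. Implied constants never depend on $K$ or $B$. They are absolute in \S\S\ref{sec:notation}--\ref{sec:sieve}; afterwards they may depend on $\kappa$, $\eps$, and an auxiliary small constant $\delta$.

\part{Arithmetic Preliminaries}

\section{Notation over Cyclotomic Fields}\label{sec:notation}

\subsection*{Basic Notions}

Let $K=\BQ(\zeta_m)$, with $m\not\equiv2\ (\mathrm{mod}\ 4)$ and $n=\varphi(m)=2r$. Let $\CO=\BZ[\zeta_m]$, let $D$ be the absolute value of the discriminant, and let $\rho$ be the residue of $\zeta_K(s)$ at $s=1$. Since $D^{1/n}=m\prod_{p|m}p^{-1/(p-1)}$, we have
\begin{equation}\label{eq:sizes}
n<m\leq w\leq2m,\qquad m=n^{1+o(1)},\qquad D^{1/n}=n^{1+o(1)}.
\end{equation}
Identify $K_\BR$ with $\BC^r$, and set
\[
|x|^2=2\sum_j|x_j|^2,\qquad \RN(x)=\prod_j|x_j|^2,\qquad \nd^\times x=\nd x/\RN(x),
\]
where $\nd x$ is the Euclidean measure. A fractional ideal $\fra$ has covolume $\sqrt D\,\RN(\fra)$. For integral $\fra$, let $\tau(\fra)$ be its number of divisors. Throughout, we put
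\[
Y=n^{n/400}.
\]

\subsection*{Ideal Lattices and Haar Measures}

The ideal lattices of all covolumes form a locally compact abelian group $\CX$ under $(x\fra)(y\frb)=xy\fra\frb$. The lattices $x\CO$ form an open subgroup $K_\BR^\times/\CO^\times$ of finite index, on which we normalize the Haar measure $\nd\Lambda$ to be the quotient of $\nd^\times x$ by the counting measure. Put $\RN(x\fra)=\RN(x)\RN(\fra)$. The kernel $\CX^1$ of $\RN$ is compact, and $\CX=\CX^1\times\BR_+$, with $\BR_+$ acting by scalars.

The lattices of covolume $1$ form a coset of $\CX^1$. We write $\EE$ for the expectation with respect to its invariant probability measure. The class number formula reads
\begin{equation}\label{eq:class}
\int_\CX F(\Lambda)\,\nd\Lambda=\rho\sqrt D\int_0^\infty \EE\,F\big(V^{-1/n}\Lambda\big)\frac{\nd V}{V}.
\end{equation}

\subsection*{Characters and Mellin Transforms}

The unitary characters $\chi$ of $\CX$ are the Hecke characters that occur in our statement of GRH. Let $\nd\chi$ be the measure dual to $\nd\Lambda$. Write
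\[
\chi(x\CO)=\prod_j(x_j/|x_j|)^{k_j}|x_j|^{2it_j},\qquad Q(\chi)=\prod_j\big(1+k_j^2+4t_j^2\big),
\]
with $k_j\in\BZ$ and $t_j\in\BR$. We call $\chi$ {\it polar} if $\chi=\RN^{it}$ for some real $t$.

Let $f$ be a real, bounded, compactly supported function on $K_\BR$ with $L^2$-norm $\|f\|>0$. For $\Re s>0$ and $\alpha\in K_\BR^\times$, define
\begin{gather*}
\breve f(s,\chi)=\int f(x)\overline{\chi(x\CO)}\,\RN(x)^s\,\nd^\times x,\qquad
\nd\nu_f(\chi)=\frac{\big|\breve f\big(\frac12,\chi\big)\big|^2}{\|f\|^2}\,\nd\chi,\\
\Psi_f(\alpha)=\frac{\RN(\alpha)^{1/2}}{\|f\|^2}\int f(\alpha x)f(x)\,\nd x .
\end{gather*}
Note that $\Psi_f(\alpha^{-1})=\Psi_f(\alpha)$ and $|\Psi_f(\alpha)|\leq1$.

\begin{lem}\label{lem:orth}
Suppose that $\sum_{u\in\CO^\times}\Psi_{|f|}(u)<\infty$. Then $\nu_f$ is a finite measure, and for every fractional ideal $\frc$,
\[
\int\chi(\frc)\,\nd\nu_f(\chi)=\sum_{\alpha\in K^\times,\ \alpha\CO=\frc}\Psi_f(\alpha).
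\]
\end{lem}

\begin{proof}
Put $F(x\CO)=\RN(x)^{1/2}\sum_{u\in\CO^\times}f(ux)$, and extend $F$ by zero to $\CX$. By unfolding, $F$ is integrable, with Fourier transform $\breve f\big(\frac12,\chi\big)$, and it is square-integrable by hypothesis. Unfolding again,
\[
\int_\CX F(\frc\Lambda)F(\Lambda)\,\nd\Lambda=\|f\|^2\sum_{\alpha\CO=\frc}\Psi_f(\alpha).
\]
Now apply Plancherel's theorem to the left-hand side.
\end{proof}

\section{Preliminaries on Hecke $L$-Functions}

In this section we assume GRH.

\subsection{Sums over Prime Ideals}

By \cite[Theorem 5.15]{IK}, for $y\geq2$,
\[
\sum_{\RN(\frp)^k\leq y}\log\RN(\frp)=y+O\big(\sqrt y\log y\log(Dy^n)\big),
\]
with an absolute constant. The terms with $k\geq2$ contribute $O(n\sqrt y)$. Hence, with or without those terms,
\begin{equation}\label{eq:PNT}
\sum_{\RN(\frp)^k\leq y}\log\RN(\frp)=y+O\big(y^{7/8}\big),\qquad y\geq n^3.
\end{equation}
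Define
\[
W(x)=\sum_{\RN(\frp)^k\leq x}\frac1{k\,\RN(\frp)^k},\qquad W=W(Y),\qquad z=\exp\big(n/\log^2n\big).
\]

\begin{lem}\label{lem:primes}
We have
\begin{gather}
\label{eq:W} W\asymp\log n,\qquad e^W\asymp\rho\, n\log n,\qquad \rho\gg1/\log n,\\
\label{eq:small} \sum_{\frp}\RN(\frp)^{-3/2}=o(W),\qquad \sum_{z<\RN(\frp)\leq Y}\RN(\frp)^{-1}=o(W).
\end{gather}
\end{lem}

\begin{proof}
If $\frp\nmid m$, then $\RN(\frp)\equiv1\ (\mathrm{mod}\ m)$, and at most $n$ primes have a given norm. If $m=p^am'$ with $a\geq1$ and $p\nmid m'$, then there are at most $\varphi(m')$ primes above $p$, each of norm greater than $m'$. Since $m$ has $o(\log n)$ prime factors,
\[
\sum_\frp\RN(\frp)^{-3/2}\leq\sum_{j\geq1}\frac n{(jm)^{3/2}}+o(\log n)=o(\log n),
\]
and in the same way $0\leq W(n^3)\ll\log n$.

For $x\geq n^3$ and $1<s\leq2$, partial summation from \eqref{eq:PNT} gives
\[
\log\zeta_K(s)=\sum_{\RN(\frp)^k\leq x}\frac1{k\,\RN(\frp)^{ks}}+\int_x^\infty\frac{\nd y}{y^s\log y}+O(1).
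\]
As $s\to1$, the integral is $-\log((s-1)\log x)+O(1)$. Therefore
\[
W(x)=\log(\rho\log x)+O(1).
\]
The lemma follows on taking $x=n^3$, $z$, and $Y$. In particular, $W-W(n^3)=\log n+O(1)$ and $W-W(z)\ll\log\log n$.
\end{proof}

\subsection{Upper Bounds for $L\big(\frac12,\chi\big)$}

Let $L(s,\chi)=\sum_{\fra}\chi(\fra)\RN(\fra)^{-s}$, summed over integral ideals. If $\chi$ is not polar, then the completed function
\[
D^{s/2}(2\pi)^{-rs}\prod_j\Gamma\big(s+\tfrac12|k_j|-it_j\big)\cdot L(s,\chi)
\]
is entire of order $1$. The next inequality is due to Soundararajan \cite{Sou} for $\zeta(s)$ and to Chandee \cite{Cha} in general. We include the proof, since the uniformity in $n$ is essential.

\begin{lem}\label{lem:Sound}
There is an absolute constant $C\geq1$ such that, for $\chi$ not polar and $x\geq e^2$,
\[
\log\big|L\big(\tfrac12,\chi\big)\big|\leq\Re\sum_{\RN(\frp)^k\leq x}\frac{\chi(\frp)^k}{k\,\RN(\frp)^{k(1/2+1/\log x)}}\frac{\log(x/\RN(\frp)^k)}{\log x}+C\,\frac{\log(DQ(\chi))}{\log x}.
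\]
\end{lem}

\begin{proof}
Write $L(s)=L(s,\chi)$ and assume $L\big(\frac12\big)\neq0$. Put $q=\log(DQ(\chi))$, so that $n\ll q$, and put $u=1/\log x$ and $\sigma_0=\frac12+u$. By Hadamard's factorization \cite[Theorem 5.6]{IK} and Stirling's formula, for $\frac12<\sigma\leq1$,
\begin{equation}\label{eq:Hadamard}
-\Re\frac{L'}{L}(\sigma)=-F(\sigma)+O(q),\qquad F(\sigma)=\sum_\gamma\frac{\sigma-1/2}{(\sigma-1/2)^2+\gamma^2},
\end{equation}
where $\frac12+i\gamma$ runs over the nontrivial zeros. As $F\geq0$, this gives
\[
\log\big|L\big(\tfrac12\big)\big|\leq\log|L(\sigma_0)|+O(uq).
\]
Next, shift the contour to the left in the integral of $-(L'/L)(\sigma+s)x^s/s^2$ over $\Re s=2$. For $\sigma\geq\sigma_0$ we obtain
\[
-\frac{L'}{L}(\sigma)=u\sum_{\RN(\frp)^k\leq x}\frac{\chi(\frp)^k\log\RN(\frp)}{\RN(\frp)^{k\sigma}}\log\frac x{\RN(\frp)^k}+u\Big(\frac{L'}{L}\Big)'(\sigma)+u\sum_\omega\frac{x^{\omega-\sigma}}{(\omega-\sigma)^2},
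\]
where $\omega$ runs over all zeros. Integrate over $\sigma\geq\sigma_0$ and take real parts. The left-hand side becomes $\log|L(\sigma_0)|$, and the first term on the right becomes the sum in the lemma. By \eqref{eq:Hadamard}, the second term becomes $-uF(\sigma_0)+O(uq)$. The nontrivial zeros contribute at most
\[
u\sum_\gamma\frac1{u^2+\gamma^2}\int_{\sigma_0}^\infty x^{1/2-\sigma}\nd\sigma=e^{-1}uF(\sigma_0).
\]
The trivial zeros $it_j-\frac12|k_j|-l$ ($l=0,1,\dots$) contribute $O(un)$. The total coefficient of $F(\sigma_0)$ is negative, and the lemma follows.
\end{proof}

For polar $\chi$, we use the factorization of $\zeta_K$ into $n$ Dirichlet $L$-functions of conductor at most $m$. Each of them satisfies the Riemann hypothesis, and hence the Lindel\"of bound \cite[Corollary 5.20]{IK}. Thus for every $\beta>0$ there is $C_\beta$, depending only on $\beta$, such that
\begin{equation}\label{eq:polar}
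\big|L\big(\tfrac12,\chi\big)\big|^2\leq C_\beta^n\big(m^nQ(\chi)\big)^\beta,\qquad \chi\text{ polar}.
\end{equation}
From \eqref{eq:polar} with $\beta=1$ and Lemma \ref{lem:Sound} with $x=e^{2C}$, we get the crude bound
\begin{equation}\label{eq:crude}
\big|L\big(\tfrac12,\chi\big)\big|^2\leq n^{2n}Q(\chi)\qquad\text{for all }\chi.
\end{equation}

\part{Analysis in Large Degree}

The results of this part are unconditional. We shall use the theorem of Pr\'ekopa \cite{Pre} that marginals of log-concave functions are log-concave. It implies the same for convolutions.

\section{Overlaps of Log-Concave Functions}

In this section and the next, $f\geq0$ is bounded, compactly supported, and log-concave on $K_\BR$, with $\|f\|>0$. For $\alpha\in K_\BR^\times$, we write $\ell_j=\log|\alpha_j|^2$.

\begin{lem}\label{lem:overlap}
For any $J\subset\{1,\dots,r\}$ and $-1<\theta<1$,
\[
\Psi_f(\alpha)\leq\exp\bigg(2|J|\theta^2-\frac\theta2\sum_{j\in J}\ell_j\bigg).
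\]
\end{lem}

\begin{proof}
We may assume that $J$ is nonempty. Put $d=2|J|$ and $\ell=\sum_{j\in J}\ell_j$. Let $p(y)$ be the marginal on $\BC^J$ of the probability density $f(x)^2/\|f\|^2$; it is log-concave. The marginal of $\RN(\alpha)f(\alpha x)^2/\|f\|^2$ is $q(y)=e^\ell p(\alpha y)$. By Cauchy--Schwarz in the remaining variables, $\Psi_f(\alpha)\leq\int\sqrt{pq}$.

Let $a_\pm=(1\pm\theta)/2$ and $s_\pm=1/(1\pm\theta)$, so that $a_++a_-=1$ and $a_\pm s_\pm=\frac12$. By H\"older's inequality and a change of variables,
\[
\int\sqrt{pq}\leq\Big(\int p^{s_-}\Big)^{a_-}\Big(\int q^{s_+}\Big)^{a_+}=e^{-\theta\ell/2}\Big(\int p^{s_-}\Big)^{a_-}\Big(\int p^{s_+}\Big)^{a_+}.
\]
As in \cite{FMW}, the function
\[
G(s)=s^d\int p(y)^s\,\nd y=\int p(y/s)^s\,\nd y
\]
is log-concave for $s>0$, by Pr\'ekopa's theorem, because $s\log p(y/s)$ is concave in $(s,y)$. Hence $G(s_-)^{a_-}G(s_+)^{a_+}\leq G(1)=1$. It follows that
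\[
\Big(\int p^{s_-}\Big)^{a_-}\Big(\int p^{s_+}\Big)^{a_+}\leq\big((1-\theta)^{a_-}(1+\theta)^{a_+}\big)^d\leq e^{d\theta^2}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:overlap}
{\rm(1)} If $\sum_j|\ell_j|\geq cn$ with $0<c\leq1$, then $\Psi_f(\alpha)\leq\exp(-c^2n/64)$.

{\rm(2)} If $M\geq4$, then $\Psi_f(\alpha)\leq\exp\big(-\frac1{16}\sum_{|\ell_j|\geq M}|\ell_j|\big)$.
\end{cor}

\begin{proof}
For (1), choose a sign such that $\sum_{j\in J}|\ell_j|\geq cn/2$ for $J=\{j:\pm\ell_j>0\}$. Take $\theta=\pm c/8$ and use $2|J|\leq n$.

For (2), choose a sign such that $J=\{j:\pm\ell_j\geq M\}$ carries at least half of the sum. Take $\theta=\pm\frac12$ and use $|J|\leq\frac14\sum_{j\in J}|\ell_j|$.
\end{proof}

\section{A Hybrid Large Sieve in the Degree Aspect}\label{sec:sieve}

\subsection{Points of Ideal Lattices in Small Balls}

The reverse Minkowski theorem \cite[Theorem 1.2]{RS} states that if every nonzero sublattice of a lattice $\Lambda\subset\BR^n$ has determinant at least $1$, then
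\begin{equation}\label{eq:RS}
\sum_{x\in\Lambda}\exp\big(-100\pi(\log n+2)^2|x|^2\big)\leq\frac32.
\end{equation}
It applies to cyclotomic ideal lattices because they are stable after scaling. This observation is also used in \cite{CGM} in the study of module lattices.

\begin{lem}\label{lem:stable}
An ideal lattice $\Lambda$ of covolume $\Delta^n$ has at most
\[
\tfrac32\exp\big(100\pi(\log n+2)^2R^2/\Delta^2\big)
\]
points of length at most $R$.
\end{lem}

\begin{proof}
Let $c$ be the minimum of $(\det A)^{1/\mathrm{rank}\,A}$ over nonzero sublattices $A\subset\Lambda$. It is attained, since only finitely many sublattices have determinant below a given bound. The inequality
\[
\det(A+A')\det(A\cap A')\leq\det A\,\det A',
\]
with $\det\{0\}=1$, shows that the sum of two minimizers is a minimizer. Multiplication by $\zeta_m$ is an isometry of $\Lambda$. So if $A$ is a minimizer, then so is $\CO A=\sum_i\zeta_m^iA$, which has rank $n$. Hence $c\geq\Delta$, and we may apply \eqref{eq:RS} to $\Delta^{-1}\Lambda$.
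\end{proof}

\subsection{The Sum of Overlaps}

\begin{prop}\label{prop:sum}
Let $n$ exceed an absolute constant. Let $\fra$ be an integral ideal of norm at most $Y$, and let $\mathcal A$ be the set of $\alpha\in K^\times$ such that $\alpha\fra$ is integral of norm at most $Y$. Then
\[
\sum_{\alpha\in\mathcal A}\Psi_f(\alpha)\leq2w\,\tau(\fra).
\]
If $\RN(\fra)<5^{n/12}$, then the factor $\tau(\fra)$ may be omitted.
\end{prop}

\begin{proof}
First consider the $\alpha\in\mathcal A$ with $\alpha\bar\alpha=1$, that is, with all $\ell_j=0$. For these, $\alpha\CO=\bar\frd\frd^{-1}$ in lowest terms, with $\frd\mid\fra$. By Kronecker's theorem, $\frd$ determines $\alpha$ up to a root of unity. Hence there are at most $w\tau(\fra)$ such $\alpha$.

The absolute logarithmic height of such an $\alpha$ is $(\log\RN(\frd))/n$. By the theorem of Amoroso and Dvornicich \cite{AD}, a nonzero element of an abelian extension of $\BQ$ is a root of unity if its height is less than $(\log5)/12$. So there are just $w$ such $\alpha$ if $\RN(\fra)<5^{n/12}$. Since $\Psi_f\leq1$, it suffices to show that the remaining $\alpha$ contribute at most $1$.

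If $\alpha\bar\alpha\neq1$, then $\alpha\bar\alpha-1$ is a nonzero element of $(\fra\bar\fra)^{-1}$, and its norm is at least $Y^{-2}$. Thus
\[
\prod_j|e^{\ell_j}-1|\geq Y^{-1}=n^{-r/200}.
\]
Let $\mu=r^{-1}\sum_j|\ell_j|$. By $|e^\ell-1|\leq|\ell|e^{|\ell|}$ and the inequality of arithmetic and geometric means, $\mu e^\mu\geq n^{-1/200}$. Hence $\mu\geq n^{-1/200}/3$, and Corollary \ref{cor:overlap} (1), with $c=n^{-1/200}/6$, gives
\begin{equation}\label{eq:gap}
\Psi_f(\alpha)^{1/2}\leq\exp\big(-n^{99/100}/4608\big).
\end{equation}

Next we estimate the sum of $\Psi_f(\alpha)^{1/2}$ over $\mathcal A$. Let $M=\frac13\log n$. For $v\in\BZ^r$, let $\mathcal A_v$ be the set of $\alpha\in\mathcal A$ such that
\[
(2v_j-1)M\leq\ell_j<(2v_j+1)M\qquad\text{for all } j.
\]
On $\mathcal A_v$ we have $|\ell_j|\geq M|v_j|$, so Corollary \ref{cor:overlap} (2) gives
\[
\Psi_f(\alpha)^{1/2}\leq\prod_jn^{-|v_j|/96}.
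\]
If $\mathcal A_v$ is nonempty, fix $\alpha_0\in\mathcal A_v$. For every $\alpha\in\mathcal A_v$, the quotient $\alpha/\alpha_0$ lies in $(\alpha_0\fra)^{-1}$, and
\[
|\alpha/\alpha_0|^2\leq ne^{2M}=n^{5/3}.
\]
The lattice $(\alpha_0\fra)^{-1}$ has covolume $\Delta^n\geq\sqrt D/Y$, so $\Delta^2\geq n^{199/200+o(1)}$ by \eqref{eq:sizes}. Lemma \ref{lem:stable} now yields $\#\mathcal A_v\leq\exp(n^{3/4})$. Summing over $v$,
\begin{equation}\label{eq:half}
\sum_{\alpha\in\mathcal A}\Psi_f(\alpha)^{1/2}\leq\exp\big(n^{3/4}\big)\big(1+4n^{-1/96}\big)^r\leq\exp\big(3n^{95/96}\big).
\end{equation}
Since $\frac{95}{96}<\frac{99}{100}$, the product of the bounds in \eqref{eq:gap} and \eqref{eq:half} is at most $1$ for large $n$.
\end{proof}

\subsection{The Large Sieve}

\begin{thm}\label{thm:sieve}
Let $n$ exceed an absolute constant. For any complex numbers $a_\fra$, indexed by integral ideals,
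\[
\int\bigg|\sum_{\RN(\fra)\leq Y}a_\fra\chi(\fra)\bigg|^2\nd\nu_f(\chi)\leq2w\sum_{\RN(\fra)\leq Y}\tau(\fra)|a_\fra|^2 .
\]
The factor $\tau(\fra)$ may be omitted for $\RN(\fra)<5^{n/12}$. In particular, $\nu_f$ has mass at most $2w$.
\end{thm}

\begin{proof}
Lemma \ref{lem:orth} applies, by Proposition \ref{prop:sum} with $\fra=\CO$. So the left-hand side is
\[
\sum_{\fra,\frb}a_\frb\overline{a_\fra}\sum_{\alpha\fra=\frb}\Psi_f(\alpha).
\]
The inner sum is nonnegative and symmetric in $\fra$ and $\frb$. Use $2|a_\fra a_\frb|\leq|a_\fra|^2+|a_\frb|^2$ and Proposition \ref{prop:sum}.
\end{proof}

\begin{cor}\label{cor:tails}
Let $P(\chi)=\sum_{\RN(\frp)^i\leq x}a_\frp\chi(\frp)^i$, with $i=1$ or $2$. Let $k\geq1$ be an integer with $x^k\leq Y$. Then, for $U>0$,
\[
\nu_f\{|P|\geq U\}\leq2w\,k!\,\bigg(\frac3{U^2}\sum_\frp|a_\frp|^2\bigg)^k .
\]
If also $x^k<5^{n/12}$, then $3$ may be replaced by $1$.
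\end{cor}

\begin{proof}
The polynomial $P^k$ is supported on ideals $\fra$ with $\RN(\fra)\leq x^k$ and $\tau(\fra)\leq3^k$. The multinomial coefficients are at most $k!$, so the squared moduli of its coefficients sum to at most $k!\big(\sum|a_\frp|^2\big)^k$. Apply Theorem \ref{thm:sieve} and Chebyshev's inequality.
\end{proof}

\section{Choice of the Test Function}\label{sec:test}

Let $B$ and $\eta$ be as in Theorem \ref{thm:main}, and let $a$ be as in \eqref{eq:round}. Set
\[
h=\eta/(100n),\qquad b=ha/\sqrt n.
\]
For $y\in\BC$, let $\phi_0(y)=c_0\exp(-1/(1-|y|^2))$ on the unit disc and $\phi_0(y)=0$ elsewhere. Here $c_0$ is the absolute constant for which $\phi(x)=\prod_jb^{-2}\phi_0(x_j/b)$ has integral $1$. The function $\phi$ is smooth, even, log-concave, and supported in $hB$. Henceforth,
\[
f=1_B*\phi,\qquad \nu=\nu_f,
\]
where the convolution is additive. Then $f$ is smooth and log-concave, and by convexity
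\begin{equation}\label{eq:sandwich}
1_{(1-h)B}\leq f\leq1_{(1+h)B},\qquad \|f\|^2\leq\int f=1.
\end{equation}

\begin{lem}\label{lem:conductor}
There is $A>0$, depending only on $\kappa$, such that $\int Q(\chi)^2\,\nd\nu(\chi)\leq n^{An}$.
\end{lem}

\begin{proof}
In polar coordinates $x_j=s_je^{i\theta_j}$, let
\[
\CD=\prod_j\CD_j,\qquad \CD_j=1-\partial_{\theta_j}^2-(1+s_j\partial_{s_j})^2 .
\]
By partial integration, the Mellin transform of $\CD f$ at $\big(\frac12,\chi\big)$ is $Q(\chi)\breve f\big(\frac12,\chi\big)$.

The support of $f$ lies in the ball of radius $R=2n^\kappa a$, and there
\[
\CD_j\big(\phi_0((x_j-y_j)/b)\big)\ll(R/b)^2,
\]
with the left-hand side vanishing unless $|x_j-y_j|\leq b$. Since $R/b\leq200n^{2\kappa+3/2}$, differentiation under the convolution gives $|\CD f|\leq n^{O(n)}g$, where $g=1_{(1+h)B}$.

Apply Lemma \ref{lem:orth} to $\CD f$ with $\frc=\CO$, and Proposition \ref{prop:sum} to the log-concave function $g$ with $\fra=\CO$. We obtain
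\[
\|f\|^2\int Q(\chi)^2\,\nd\nu(\chi)\leq n^{O(n)}\|g\|^2\sum_{u\in\CO^\times}\Psi_g(u)\leq n^{O(n)}\|g\|^2 .
\]
Finally, $\|g\|^2\leq2\|f\|^2$ by \eqref{eq:sandwich}.
\end{proof}

\part{Proof of Theorem \ref{thm:main}}

\section{Setup}

With $f$ as in \S\ref{sec:test}, we introduce the smoothed count and its mean square error:
\[
S_V(\Lambda)=\sum_{x\in\Lambda\smallsetminus\{0\}}f\big(V^{-1/n}x\big),\qquad I(\Lambda)=\int_0^\infty(S_V(\Lambda)-V)^2\frac{\nd V}{V^2}.
\]
The following identity is the $L^2$ form of Hecke's integral formula.

\begin{lem}\label{lem:Hecke}
We have
\[
\EE\,I(\Lambda)=\frac{\|f\|^2}{\rho}\int\big|L\big(\tfrac12,\chi\big)\big|^2\nd\nu(\chi).
\]
\end{lem}

\begin{proof}
Let $\chi$ be trivial on the scalars $\BR_+$, and put $c_\chi(V)=\EE\big(S_V(\Lambda)\overline{\chi(\Lambda)}\big)$. The pairs $(\Lambda,x)$ with $x\in\Lambda\smallsetminus\{0\}$ correspond to the pairs $(\fra,x)$ with $\fra$ integral and $x\in K_\BR^\times$, via $\Lambda=x\fra^{-1}$. Hence, for $\Re s>1$,
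\[
\int_\CX S_1(\Lambda)\overline{\chi(\Lambda)}\,\RN(\Lambda)^s\,\nd\Lambda=L(s,\chi)\breve f(s,\chi).
\]
By \eqref{eq:class}, this says that
\[
\int_0^\infty c_\chi(V)V^{-s}\frac{\nd V}V=\rho^{-1}D^{(s-1)/2}L(s,\chi)\breve f(s,\chi).
\]
Since $f$ is smooth, $\breve f(s,\chi)$ decays rapidly in vertical strips within $\Re s>0$. We apply Mellin inversion and move the contour to $\Re s=\frac12$. A pole is crossed only if $\chi=1$, and its residue is $V$. By Plancherel's theorem on $\BR_+$,
\[
\int_0^\infty|c_\chi(V)-1_{\chi=1}V|^2\frac{\nd V}{V^2}=\frac1{2\pi\rho^2\sqrt D}\int_\BR\big|L\big(\tfrac12+it,\chi\big)\breve f\big(\tfrac12+it,\chi\big)\big|^2\nd t.
\]
Now sum over $\chi$. By Parseval's identity on $\CX^1$, the left-hand side sums to $\EE\,I(\Lambda)$. Every character of $\CX$ is uniquely of the form $\chi\RN^{-it}$. By \eqref{eq:class}, the dual measure in these coordinates is the product of the counting measure and $\nd t/(2\pi\rho\sqrt D)$. The identity follows.
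\end{proof}

The problem is thus reduced to the following second moment bound.

\begin{prop}\label{prop:moment}
Assume GRH. For $n$ sufficiently large in terms of $\kappa$ and $\eps$,
\[
\int\big|L\big(\tfrac12,\chi\big)\big|^2\nd\nu(\chi)\leq\rho\,n^{2+\eps}.
\]
Consequently, $\EE\,I(\Lambda)\leq n^{2+\eps}$.
\end{prop}

We now deduce Theorem \ref{thm:main} and Corollary \ref{cor:main} from Proposition \ref{prop:moment}. The function $Z_V$ is nondecreasing in $V$, and \eqref{eq:sandwich} gives
\begin{equation}\label{eq:ZS}
Z_{(1-\eta/100)V}\leq S_V\leq Z_{(1+\eta/50)V}.
\end{equation}
If $Z_V>(1+\eta)V$, then
\[
S_{V'}-V'\geq Z_V-V'\geq\eta V/2\qquad\text{for } (1+\eta/4)V\leq V'\leq(1+\eta/2)V.
\]
If $Z_V<(1-\eta)V$, then
\[
V'-S_{V'}\geq V'-Z_V\geq\eta V/2\qquad\text{for } (1-\eta/2)V\leq V'\leq(1-\eta/4)V.
\]
In either case $I(\Lambda)\geq\eta^3V/64$. So the failure of \eqref{eq:main} implies $I(\Lambda)\geq\eta^3V_0/64$. Theorem \ref{thm:main} follows from Markov's inequality and Proposition \ref{prop:moment}, used with $\eps/2$.

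For Corollary \ref{cor:main}, take $\eta=\frac12$. We may assume $T\geq8$. If $\lambda_B^n>T$, then $Z_T=0$, so $I(\Lambda)\geq T/512$ by the above. If $\lambda_B^n<1/T$, then \eqref{eq:ZS} gives $S_V\geq1$ for $2/T\leq V\leq4/T$, so $I(\Lambda)\geq T/16$. Markov's inequality proves the first assertion. The second is the case $T=n^3$ with $B$ the Euclidean ball.

\section{First Reductions}

Let $A$ be as in Lemma \ref{lem:conductor}, and put $Q_0=n^{(A+2)n}$. By \eqref{eq:crude}, the characters with $Q(\chi)>Q_0$ contribute to the second moment at most
\[
\frac{n^{2n}}{Q_0}\int Q(\chi)^2\,\nd\nu(\chi)\leq1.
\]

Next, consider the polar characters $\chi=\RN^{it}$ with $Q(\chi)\leq Q_0$. For these $|t|\leq n^{A+2}$, so by \eqref{eq:PNT} and partial summation,
\[
\sum_{\RN(\frp)\leq Y}\chi(\frp)\log\RN(\frp)=\frac{Y^{1+it}}{1+it}+O\big((1+|t|)Y^{7/8}\big).
\]
This has modulus at least $Y^{9/10}$. By Theorem \ref{thm:sieve}, the squared modulus of the sum has $\nu$-integral $O(wY\log Y)$. Hence these characters form a set of measure at most $Y^{-1/2}$. On this set $\big|L\big(\frac12,\chi\big)\big|^2\leq Y^{1/2}$, by \eqref{eq:polar} with $\beta$ small in terms of $A$. So they also contribute at most $1$.

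Let $\Omega$ be the set of characters that are not polar and satisfy $Q(\chi)\leq Q_0$, and put
\[
\mu(U)=\nu\big\{\chi\in\Omega:\log\big|L\big(\tfrac12,\chi\big)\big|\geq U\big\}.
\]

\begin{lem}\label{lem:final}
Fix $0<\delta\leq\frac18$. For $n$ sufficiently large and $U\geq\delta W$,
\[
\mu(U)\ll w\,e^{-3U}+w\sqrt W\exp\big(-(1-4\delta)^2U^2/W\big).
\]
\end{lem}

Assuming this lemma, and using $\mu(U)\leq2w$ for $U<\delta W$, we obtain
\[
\int_\Omega\big|L\big(\tfrac12,\chi\big)\big|^2\nd\nu(\chi)=2\int_{-\infty}^\infty e^{2U}\mu(U)\,\nd U\ll w\,W\exp\big(W/(1-4\delta)^2\big).
\]
By \eqref{eq:sizes} and \eqref{eq:W}, this is $O(\rho\,n^{2+\eps/2})$ if $\delta$ is small in terms of $\eps$. Since $\rho\gg1/\log n$, the two earlier contributions are negligible, and Proposition \ref{prop:moment} follows.

\section{Completion: Proof of Lemma \ref{lem:final}}

We follow the large deviation argument of \cite{Sou}, with Corollary \ref{cor:tails} as the mean value estimate.

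On $\Omega$ we have $\log(DQ(\chi))\ll\log Y$. In view of \eqref{eq:crude}, there is a constant $C_1\geq1$, depending only on $\kappa$, such that
\[
\log\big|L\big(\tfrac12,\chi\big)\big|\leq C_1\log Y,\qquad C\log(DQ(\chi))\leq C_1\log Y
\]
on $\Omega$, where $C$ is as in Lemma \ref{lem:Sound}. We may therefore assume $U\leq C_1\log Y$. Set
\[
H=C_1/\delta,\qquad x=Y^{H/U},\qquad k_1=\lfloor U/H\rfloor.
\]
Since $U\geq\delta W\to\infty$, we have
\[
e^2\leq x\leq Y,\qquad x^{k_1}\leq Y,\qquad U/(2H)\leq k_1\leq U.
\]

Apply Lemma \ref{lem:Sound} with this $x$. Its last term is at most $\delta U$. By \eqref{eq:small}, the cubes and higher powers of primes contribute $o(W)$, which is also at most $\delta U$. Hence
\[
\log\big|L\big(\tfrac12,\chi\big)\big|\leq|P_0(\chi)|+|P_1(\chi)|+|P_2(\chi)|+2\delta U,
\]
where $P_0$, $P_1$, and $P_2$ are the parts of the sum over the primes of norm at most $z$, the primes of norm greater than $z$, and the squares of primes, respectively. Their coefficients do not depend on $\chi$. Every $\chi$ counted by $\mu(U)$ satisfies at least one of
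\[
|P_1(\chi)|\geq\delta U,\qquad|P_2(\chi)|\geq\delta U,\qquad|P_0(\chi)|\geq U_0,
\]
with $U_0=(1-4\delta)U\geq U/2$.

\subsection{The Sums $P_1$ and $P_2$}

By \eqref{eq:small}, the squares of the coefficients of $P_1$ or $P_2$ sum to $o(W)=o(U)$. For $i=1,2$, Corollary \ref{cor:tails} with $k=k_1$ gives
\[
\nu\{|P_i|\geq\delta U\}\leq2w\bigg(\frac{3k_1\cdot o(U)}{\delta^2U^2}\bigg)^{k_1}\leq2w\,e^{-6Hk_1}\leq2w\,e^{-3U}
\]
for large $n$.

\subsection{The Sum $P_0$ for $U\geq12e^{6H}W$}

The squares of the coefficients of $P_0$ sum to at most $W$. Again with $k=k_1$,
\[
\nu\{|P_0|\geq U_0\}\leq2w\bigg(\frac{12k_1W}{U^2}\bigg)^{k_1}\leq2w\,e^{-6Hk_1}\leq2w\,e^{-3U}.
\]

\subsection{The Sum $P_0$ for $U<12e^{6H}W$}

Now take $k=\lfloor U_0^2/W\rfloor$, so that $1\leq k\ll W\ll\log n$. Then $z^k=\exp(O(n/\log n))$ is less than both $Y$ and $5^{n/12}$. As $P_0$ is supported on primes of norm at most $z$, the sharper form of Corollary \ref{cor:tails} applies, and Stirling's formula gives
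\[
\nu\{|P_0|\geq U_0\}\leq2w\,k!\bigg(\frac W{U_0^2}\bigg)^k\leq2w\,\frac{k!}{k^k}\ll w\sqrt W\exp\big(-U_0^2/W\big).
\]
These three estimates prove Lemma \ref{lem:final}, and hence Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\end{document}
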